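\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{note}[theorem]{Note}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\JSR}{JSR}
\DeclareMathOperator{\dist}{dist}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\mom}{\mathfrak{m}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title[Almost every pair has an SMP]{Almost every pair of real $2\times2$ matrices has a spectrum maximizing product}
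\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Maesumi conjectured that Lebesgue almost every finite family of matrices has a spectrum maximizing product (SMP), that is, a product attaining the joint spectral radius. We prove this for pairs of real $2\times2$ matrices, including the regions left open by Laskawiec's partial classification. Outside a closed subset of $\R^8$ of Hausdorff dimension $7$, an SMP exists, it is unique up to trace identities, it survives perturbation, and every ergodic maximizing measure comes from an SMP. The value $7$ is sharp. The same holds, with $4k-1$ in place of $7$, for $k$-tuples with positive determinants and for $k$-tuples with positive entries. The proof shows that optimal sequences are typically codings of an interval exchange, and then excludes the aperiodic ones using the spectral theory of Schr\"odinger operators.
\end{abstract}
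\maketitle

\section{Introduction}
How fast can a product of matrices grow when its factors are drawn from a fixed finite list? Let $\bA=(A_0,\dots,A_{k-1})$, $k\ge2$, be a tuple of square matrices. For a word $w=w_1\cdots w_n$ in the letters $0,\dots,k-1$, write $|w|=n$ and $A_w=A_{w_n}\cdots A_{w_1}$. We use $|\cdot|$ also for Euclidean vector and operator norms, and $\rho$ for the spectral radius.

\begin{definition}
The \emph{joint spectral radius} of $\bA$, introduced in \cite{RS}, is
\[
\JSR(\bA)=\lim_{n\to\infty}\max_{|w|=n}|A_w|^{1/n}.
\]
A primitive word $w$ (one that is not a power of a shorter word) is a \emph{spectrum maximizing product}, or \emph{SMP}, if $\rho(A_w)^{1/|w|}=\JSR(\bA)$.
\end{definition}

The finiteness conjecture of Lagarias and Wang \cite{LW} asserted that an SMP always exists. Bousch and Mairesse \cite{BM} refuted it with a pair of $2\times2$ matrices. Maesumi \cite[Conjecture 8]{Mae} conjectured a positive answer to the first half of the following question, and Bochi and Laskawiec \cite{BL} suggested one to the second half.

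\begin{question}\label{q:main}
Does Lebesgue almost every tuple have an SMP? Are the exceptions nowhere dense?
\end{question}

For pairs of real $2\times2$ matrices, Laskawiec \cite{Las} proved that an SMP exists, and is almost surely unique, if the pair is crossing or one of the determinants is not positive. For co-parallel pairs he proved that an SMP, if there is one, is Sturmian. Gao \cite{Gao} then showed that these pairs, and more generally all balanced pairs, have a unique maximizing measure. In certain families $(A,tB)$ of this kind, the values of $t$ with no SMP form a set of dimension zero \cite{MS}.

All these results identify the optimal words explicitly. They leave out two open sets of pairs with positive determinants: the anti-parallel pairs, and the pairs in which a matrix has non-real eigenvalues. Non-Sturmian SMPs occur there, and even generic uniqueness fails \cite{BL}. We answer Question~\ref{q:main} for all pairs, without identifying the words.

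Let $\sigma$ be the shift on $\Sigma_k=\{0,\dots,k-1\}^{\Z}$, and let $\omega[a,b)$ be the word $\omega_a\cdots\omega_{b-1}$. The \emph{Lyapunov exponent} of an invariant probability measure $\mu$ is
\[
\lambda(\bA,\mu)=\lim_{n\to\infty}\frac1n\int\log|A_{\omega[0,n)}|\,d\mu(\omega).
\]
Its maximum is $\log\JSR(\bA)$, and it is attained at an ergodic measure \cite{Mor13}. Measures that attain it are called \emph{maximizing}. A primitive word $w$ is an SMP exactly when the measure $\mu_w$ on the periodic orbit of $\cdots www\cdots$ is maximizing.

Two words $w,w'$ are \emph{isospectral} if $\tr A_w=\tr A_{w'}$ for all tuples of $2\times2$ matrices. They then contain each letter equally often, so $A_w$ and $A_{w'}$ always have the same eigenvalues. For pairs, this means that they have the same Fricke polynomial.

\begin{definition}
A tuple $\bA\in M_2(\R)^k$ is \emph{stable} if there is a non-empty finite set $\mathcal S$ of pairwise isospectral primitive words such that, for every tuple in some neighborhood of $\bA$, the ergodic maximizing measures are exactly the measures $\mu_w$ with $w\in\mathcal S$.
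\end{definition}

Stable tuples form an open set, and each of them has an SMP. Our main result is the following.

\begin{theorem}\label{t:pairs}
The pairs in $M_2(\R)^2\cong\R^8$ that are not stable form a closed set of Hausdorff dimension $7$. The pairs with no SMP also form a set of Hausdorff dimension $7$. In particular, every pair in an open dense set of full Lebesgue measure has an SMP, which is unique up to isospectrality.
\end{theorem}

The method is not restricted to two matrices. Let $\cR_k\subset M_2(\R)^k$ be the open set of tuples of invertible matrices in which either all determinants are positive or all entries are positive.

\begin{theorem}\label{t:tuples}
For every $k\ge2$, the tuples in $\cR_k$ that are not stable form a set of Hausdorff dimension $4k-1$. So do the tuples in $\cR_k$ with no SMP.
\end{theorem}

\subsection{Some notes on the theorems}
\begin{enumerate}[label=(\roman*)]
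\item Isospectrality cannot be replaced by cyclic permutation. On an open set of pairs, both $A^2BAB^2$ and $B^2ABA^2$ are SMPs \cite{BL}. Theorem~\ref{t:pairs} says that trace identities are the only typical cause of non-uniqueness.
\item Near a stable tuple, the joint spectral radius is the algebraic function $\rho(A_w)^{1/|w|}$ for one fixed word $w$.
\item The pairs that have a non-periodic ergodic maximizing measure lie in a closed null set. This applies to all the sets $M_\mu$ of \cite[Question 5.4]{BL} at once.
\item By Theorem~\ref{t:tuples}, almost every tuple of non-negative $2\times2$ matrices is stable, whatever the signs of the determinants.
\item The suspicion in \cite[Note 9.9]{Las} that the counterexamples have dimension zero is correct along almost every family $(A,tB)$; see Corollary~\ref{c:slices}.
\item We do not prove Maesumi's conjecture in general. Section~\ref{s:open} lists what is left.
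\end{enumerate}

\subsection{Some notes on the method}
For Birkhoff averages, typical periodicity of maximizing measures is known in a topological sense \cite{Con} and, in several settings, in a probabilistic sense \cite{GSZ,HKL}. Those results draw their perturbations from an infinite-dimensional space. Here there are only $4k$ parameters, and by (i) they do not even distinguish all periodic orbits.

The plan of first proving low complexity and then periodicity follows Gao, Shen and Zhang \cite{GS,GSZ}. The cross-ratio inequality of Section~\ref{s:complexity} is due to Bochi and Rams \cite{BR}, who deduced zero entropy from it under domination and a non-overlapping condition. We assume neither. Domination along optimal sequences, and their approximation by periodic orbits, come from Morris \cite{Mor10,Mor13} and Bressaud and Quas \cite{BQ}. The passage from analyticity to exponential separation is modeled on Hochman \cite{Hoc}; see \cite{ST} for positive matrices. Section~\ref{s:schr} borrows the route from Kotani's theorem to zero measure spectrum \cite{DL}, the idea of gap labelling \cite{DF}, and an elementary case of the ``magic formula'' of \cite{DKS}.

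The argument proceeds as follows.
\begin{enumerate}
\item We fix notation and settle two easy regions (Sections~\ref{s:prelim} and \ref{s:easy}).
\item We extend the invariant directions to complex tuples, and bound the size of the sets where analytic functions are small (Sections~\ref{s:holo} and \ref{s:small}).
\item We show that the optimal sequences typically code an interval exchange (Section~\ref{s:complexity}).
\item We show that if such a coding is aperiodic, then Schr\"odinger matrices distinguish some of its periodic approximations (Section~\ref{s:schr}).
\item Two approximations that are distinguished in this way are rarely both close to optimal. This gives stability (Section~\ref{s:stable}). Sharpness is proved in Section~\ref{s:sharp}.
\end{enumerate}

\section{Extremal norms and subshifts}\label{s:prelim}
Put $N=4k$. A subset of $M_2(\R)^k\cong\R^N$ is \emph{thin} if its Hausdorff dimension is at most $N-1$. Countable unions of thin sets are thin. So are semialgebraic sets with empty interior, and zero sets of non-zero analytic functions on a ball. In particular we may, and do, assume that all matrices are invertible. We write $\varrho=\JSR(\bA)$. This is a continuous function of $\bA$ \cite{Jun}, and $\varrho^2\ge\max_i|\det A_i|$. The letter $C$ denotes constants that may change from line to line.

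A \emph{subshift} is a non-empty closed invariant set $X\subseteq\Sigma_k$. Let $\cL_n(X)$ be the set of its factors of length $n$, let $\cL(X)=\bigcup_n\cL_n(X)$, and let $p_X(n)=\#\cL_n(X)$. The \emph{Rauzy graph} $G_n(X)$ has vertex set $\cL_n(X)$ and edge set $\cL_{n+1}(X)$, each edge leading from its prefix to its suffix. Its bi-infinite paths form a subshift $X^{(n)}\supseteq X$.

\begin{definition}
An \emph{$n$-cycle} of $X$ is a periodic orbit $U\subseteq X^{(n)}$ that runs around a simple cycle of $G_n(X)$. Its least period $|U|$ is the length of that cycle, so $|U|\le p_X(n)$.
\end{definition}

We identify periodic orbits with their invariant measures. Every circulation on a finite graph is a non-negative combination of simple cycles. Therefore:
\begin{equation}\label{e:circ}
\parbox{0.85\textwidth}{on words of length $n+1$, every invariant measure on $X^{(n)}$ agrees with a convex combination of $n$-cycles of $X$.}
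\end{equation}

A tuple is \emph{irreducible} if its matrices have no common real eigenvector. It then has an \emph{extremal norm}, that is, a norm $\|\cdot\|$ on $\R^2$ with $\|A_i\|\le\varrho$ for all $i$ \cite{Jun}. To such a norm we attach the \emph{extremal subshift}
\[
K=\{\omega\in\Sigma_k:\ \|A_w\|=\varrho^{|w|}\text{ for every factor $w$ of }\omega\}.
\]
The next lemma is standard; compare \cite{Mor13}.

\begin{lemma}\label{l:norms}
Every irreducible tuple has a neighborhood and a constant $c_0\in(0,1)$ such that the following hold for all $\bA$ in that neighborhood.
\begin{enumerate}[label=(\alph*)]
\item Every extremal norm, after rescaling, satisfies $|x|\le\|x\|\le|x|/c_0$. Hence every extremal subshift $K$ is contained in
\[
\widehat K(\bA)=\{\omega:\ |A_w|\ge c_0\varrho^{|w|}\text{ for every factor $w$ of }\omega\}.
\]
\item An invariant measure is maximizing if and only if it is supported on $K$, and if and only if it is supported on $\widehat K(\bA)$.
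\item Let $\bA_j\to\bA$ and fix $n$. Then $\widehat K(\bA_j)\subseteq\widehat K(\bA)^{(n)}$ for large $j$. If extremal norms for $\bA_j$ converge, then the limit is extremal for $\bA$, and the extremal subshifts satisfy $K_j\subseteq K^{(n)}$ for large $j$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) By irreducibility, $\max_i|\det(x,A_ix)|$ is bounded below for $|x|=1$, uniformly in a neighborhood. Rescale the norm so that its unit ball has Euclidean circumradius $1$, attained at $x$. The ball contains $\pm x$ and $\pm A_ix/\varrho$, and so it contains a Euclidean disc of definite radius.

(b) Assume $\varrho=1$. By subadditivity, $\lambda(\bA,\mu)=\inf_n\frac1n\int\log\|A_{\omega[0,n)}\|\,d\mu$. The integrands are non-positive, so the infimum is zero exactly when they all vanish on the support of $\mu$. A measure on $\widehat K(\bA)$ clearly has non-negative exponent.

(c) The conditions defining these sets pass to limits. Now use compactness and shift invariance.
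\end{proof}

\section{What happens in the easy regions?}\label{s:easy}
We begin with the case in which one matrix is both conformal and optimal.

\begin{lemma}\label{l:conformal}
Outside a thin set, every tuple with $\varrho^2=\max_i|\det A_i|$ is stable.
\end{lemma}
\begin{proof}
Say $\varrho^2=|\det A_0|$, so both eigenvalues of $A_0$ have modulus $\varrho$. Discard the thin set where the tuple is reducible or a power of $A_0$ has a double eigenvalue. Then $A_0/\varrho$ is an irrational rotation for some Euclidean norm $|\cdot|_0$. The associated operator norm depends continuously and semialgebraically on $A_0$.

An extremal norm is not increased by this rotation. Hence it is invariant under all rotations, and it is a multiple of $|\cdot|_0$. Thus $|A_i|_0^2\le\det A_0$ for all $i$. Equality for some $i\ne0$ defines a semialgebraic set with empty interior, as one sees by rescaling $A_i$. Otherwise the inequalities for $i\ne0$ are strict and persist nearby. Since $\lambda(\bA,\mu)\le\sum_i\mu[i]\log|A_i|_0$, the only maximizing measure nearby is $\mu_0$.
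\end{proof}

The next lemma adds stability to the classification in \cite{Las}, from which the symmetrization argument is taken.

\begin{lemma}\label{l:negative}
Outside a thin set, every pair $(A,B)$ with $\det B<0$ is stable.
\end{lemma}
\begin{proof}
If $\det(XY-YX)>0$, then in some basis $XY-YX$ is a non-zero antisymmetric matrix. Since $\tr X(XY-YX)=\tr Y(XY-YX)=0$, both $X$ and $Y$ are symmetric in that basis.

We may assume $\det(AB-BA)\ne0$. If this number is positive, then $|A|=\rho(A)$ and $|B|=\rho(B)$ in a suitable basis. Unless $\rho(A)=\rho(B)$, the matrix of larger spectral radius gives the only maximizing measure. These conditions are open, so the pair is stable.

Suppose $\det(AB-BA)<0$. The commutator of $AB$ and $B$ is $(AB-BA)B$, which has positive determinant. So we may take $B$ and $AB$ symmetric. Then $BA^{\mathsf T}=AB$, and hence every $A^nB$ is symmetric. Put $t_n=\rho(A^nB)^{1/(n+1)}=|A^nB|^{1/(n+1)}$. For an ergodic measure $\mu\ne\mu_0$, almost every sequence is a concatenation of blocks $10^n$, $n\ge0$. Therefore
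\[
\lambda\big((A,B),\mu\big)\le\sum_{n\ge0}(n+1)\,\mu[10^n1]\log t_n,\qquad\text{where}\quad\sum_{n\ge0}(n+1)\,\mu[10^n1]=1.
\]
So $\varrho=\max\{\rho(A),\sup_nt_n\}$, and a maximizing $\mu$ uses only blocks with $t_n=\varrho$. The same is true for nearby pairs. Discard the pairs where two of the numbers $\rho(A),t_0,t_1,\dots$ agree. Rescaling $B$ shows that they form a thin set.

If $\varrho>\rho(A)$, fix $\tau\in(\rho(A),\varrho)$. Then $t_n<\tau$ for all large $n$, uniformly in a neighborhood. So a single $t_n$ is the largest throughout a smaller neighborhood.

If $\varrho=\rho(A)$, then by Lemma~\ref{l:conformal} we may assume that $A$ has a simple dominant eigenvalue, with spectral projection $\Pi$. The numbers $(t_n/\rho(A))^{n+1}$ are less than $1$, and they converge locally uniformly to $\rho(\Pi B)/\rho(A)$. This limit equals $1$ only on a thin set. Off that set they stay below $1$ in a neighborhood, where $\mu_0$ is then the only maximizing measure.
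\end{proof}

\section{Holomorphic description of the invariant directions}\label{s:holo}
A matrix $M\in GL(2,\C)$ acts on the Riemann sphere of lines in $\C^2$ by a M\"obius map $f_M$. We use the chordal metric $\dist([x],[y])=|\det(x,y)|/(|x||y|)$, whose balls $D(\cdot,\cdot)$ are round discs.

\begin{definition}
We write $e^u_{\bA}(\omega)=L$ if every limit point of $A_{\omega[-n,0)}/|A_{\omega[-n,0)}|$, as $n\to\infty$, has rank one and image $L$. We write $e^s_{\bA}(\omega)=L$ if every limit point of $A_{\omega[0,n)}/|A_{\omega[0,n)}|$ has rank one and kernel $L$.
\end{definition}

When these lines exist, $e^u$ depends only on the past $(\omega_j)_{j<0}$, and $e^s$ depends only on the future $(\omega_j)_{j\ge0}$. The matrix $A_{\omega_0}$ carries the lines at $\omega$ to the lines at $\sigma\omega$.

Let $\cD\subset GL(2,\C)^k$ be the set of tuples for which some open round disc $D$ satisfies $f_{A_i}(\overline D)\subset D$ for all $i$. By the Schwarz lemma, the discs $f_{A_{\omega[-n,0)}}(\overline D)$ shrink to a point, and this point is $e^u_{\bA}(\omega)$. In the same way, the inverse maps and the complementary disc give $e^s_{\bA}(\omega)$. Both lines are holomorphic in $\bA\in\cD$, for every $\omega$.

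\begin{lemma}\label{l:D}
The set $\cD$ is open and connected, and its closure contains $\cR_k$. It contains a tuple for which $e^u$ separates distinct pasts, $e^s$ separates distinct futures, and $A_w,A_{w'}$ have no common eigenvector whenever $ww'\ne w'w$.
\end{lemma}
\begin{proof}
Openness is clear. A M\"obius map sending the closed unit disc into its interior is an automorphism of the disc followed by a map $\zeta\mapsto c+t\zeta$ with $t>0$ and $|c|+t<1$. So the matrices with this property form a connected set. Since $GL(2,\C)$ is connected and acts transitively on discs, $\cD$ is connected.

Matrices with positive determinant preserve the upper half-plane, and positive matrices map the right half-plane into itself. Composing with a strict contraction of the half-plane that is close to the identity gives a tuple in $\cD$.

Finally, take the $A_i$ close to rank one matrices with distinct images in $D$ and distinct kernels outside $\overline D$. The discs $f_{A_i}(\overline D)$ are then disjoint, and so are the preimages of the complementary disc. This gives the two separation properties. If $ww'\ne w'w$, the periodic sequences generated by $w$ and $w'$ have different pasts and different futures. So the four eigendirections of $A_w$ and $A_{w'}$ are distinct.
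\end{proof}

From here to the end of Section~\ref{s:stable}, we work near a fixed irreducible tuple $\bA^0\in\cR_k$ with $\JSR(\bA^0)^2>\max_i|\det A^0_i|$. We rescale so that $\JSR(\bA^0)=1$, and we take $c_0$ from Lemma~\ref{l:norms}. For a small radius $r\le1$, let $\Omega$ be the closed \emph{real} ball of radius $r$ about $\bA^0$. Let $\Omega_t$ be the open \emph{complex} ball of radius $tr$ about $\bA^0$.

\begin{lemma}\label{l:dom}
There are $r,\delta,C>0$, $\theta\in(0,1)$, an integer $m$, and a subshift $Y$ defined by a list of allowed words of length $2m$, with the following properties.
\begin{enumerate}[label=(\alph*)]
\item Lemma~\ref{l:norms} applies on $\Omega$, and $\widehat K(\bA)\subseteq Y$ for all $\bA\in\Omega$.
\item For $\omega\in Y$, the lines $e^u_{\bA}(\omega)$ and $e^s_{\bA}(\omega)$ exist, are holomorphic in $\bA\in\Omega_{20}$, and are at distance at least $\delta$.
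\item If $\omega,\omega'\in Y$ agree on $[-n,0)$, then $\dist(e^u_{\bA}(\omega),e^u_{\bA}(\omega'))\le C\theta^n$ on $\Omega_{20}$. If they agree on $[0,n)$, the same holds for $e^s$.
\item For a periodic orbit in $Y$ and $\bA\in\Omega_{20}\cup\cD$, the product over one period has eigenvalues of different moduli.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $Y$ consist of the sequences all of whose factors $w$ of length $2m$ satisfy $|A^0_w|\ge c_0/2$. Once $m$ is chosen, (a) holds for small $r$ by continuity.

All words satisfy $|A^0_w|\le1/c_0$. Hence $|A^0_w|\ge c_0^2/2$ for $w\in\cL_m(Y)$. The determinants of these matrices tend to zero as $m\to\infty$. So $A^0_w$ is within $o(1)$ of a real rank one matrix $R_w$ of the same norm, with image $u_w$ and kernel $s_w$, say. If $ww'\in\cL_{2m}(Y)$ with $|w|=|w'|=m$, and $m$ is large, then
\[
c_0/3\le|R_{w'}R_w|=|R_{w'}|\,|R_w|\dist(u_w,s_{w'}).
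\]
So $\dist(u_w,s_{w'})\ge3\delta$, where $\delta=c_0^3/9$.

Take $m$ large and then $r$ small. All tuples in $\overline{\Omega_{20}}$ are then invertible, and their products $A_w$ are close to $R_w$. So $f_{A_w}$ maps the complement of $D(s_w,\delta)$ into $D(u_w,\delta/2)$, and its inverse maps the complement of $D(u_w,\delta)$ into $D(s_w,\delta/2)$. For consecutive blocks $w,w'$ this gives
\[
f_{A_{w'}}\big(\overline D(u_w,\delta)\big)\subset D(u_{w'},\delta/2),\qquad
f_{A_w}^{-1}\big(\overline D(s_{w'},\delta)\big)\subset D(s_w,\delta/2).
\]
By the Schwarz lemma, these maps contract the hyperbolic metrics of the discs by a uniform factor. Nested images therefore shrink exponentially fast, and they shrink to $e^u$ and $e^s$. This proves (b) and (c). For (d), a power of the product maps a closed disc into its interior.
\end{proof}

To measure the distance between two directions holomorphically, choose a real unit vector in each line $u_w$. Let $v_{\bA}(\omega)\in e^u_{\bA}(\omega)$ be the vector whose scalar product with the unit vector of $u_{\omega[-m,0)}$ is $1$. Put
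\[
g_{\omega,\omega'}(\bA)=\tfrac12\det\big(v_{\bA}(\omega),v_{\bA}(\omega')\big).
\]
This function is holomorphic on $\Omega_{20}$ and real at real points. Its modulus lies between $\frac12\dist(e^u_{\bA}(\omega),e^u_{\bA}(\omega'))$ and $\dist(e^u_{\bA}(\omega),e^u_{\bA}(\omega'))\le1$.

\begin{lemma}\label{l:nondeg}
There is $\kappa_0\ge1$ such that $\max_\Omega|g_{\omega,\omega'}|\ge e^{-\kappa_0}$ whenever $\omega,\omega'\in Y$ and $\omega_{-1}\ne\omega'_{-1}$. The same holds for the functions built from $e^s$ whenever $\omega_0\ne\omega_0'$.
\end{lemma}
\begin{proof}
The maximum is continuous on a compact set of pairs $(\omega,\omega')$, so it suffices to show that it is never zero. If it were zero, then $e^u_{\bA}(\omega)=e^u_{\bA}(\omega')$ on all of $\Omega_{20}$. By Lemma~\ref{l:D}, this ball meets $\cD$, and the identity extends to the connected set $\cD$. This contradicts the last assertion of that lemma. The proof for $e^s$ is the same.
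\end{proof}

\section{Where can an analytic function be small?}\label{s:small}
We use two known facts. The first is the usual consequence of the two-constants theorem \cite{Ran}, applied on complex lines and along a chain of balls.

\begin{lemma}\label{l:twoconst}
Let $\mathcal W\subseteq\C^N$ be open and connected. Let $T\subset\mathcal W$ be compact, and let $T_0\subset\mathcal W$ be a closed ball of $\R^N$ or of $\C^N$. There is $\vartheta>0$ such that $\max_T|g|\le(\max_{T_0}|g|)^\vartheta$ for every holomorphic $g$ on $\mathcal W$ with $|g|\le1$.
\end{lemma}

The second is a theorem of Wongkew \cite{Won}. Let $Z$ be the part of the zero set of a non-zero real polynomial of degree at most $D$ that lies in the unit ball of $\R^N$. For $\eps\le1$, the $\eps$-neighborhood of $Z$ has volume at most $C_ND^N\eps$.

\begin{lemma}\label{l:cover}
There are $a,C>0$ with the following property. Let $g$ be holomorphic on $\Omega_{10}$ and real at real points. Assume that $|g|\le1$ and $\max_\Omega|g|\ge e^{-\kappa}$, where $\kappa\ge1$. Then for $0<\eps\le1/2$, the set $\{x\in\Omega:|g(x)|\le\eps^{a\kappa}\}$ can be covered by
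\[
C\big(\kappa\log(1/\eps)\big)^N\eps^{1-N}
\]
balls of radius $\eps$.
\end{lemma}
\begin{proof}
After an affine change of variables, $\Omega$ is the unit ball. Choose $x^*\in\Omega$ with $|g(x^*)|\ge e^{-\kappa}$. For $x\in\Omega$, the function $h(t)=g(x+t(x^*-x))$ is holomorphic for $|t|\le4$. In that disc slit along $[0,\eps/2]$, the harmonic measure of the slit seen from $t=1$ is at least $c/\log(1/\eps)$, for an absolute constant $c>0$. The two-constants theorem gives $\max_{[0,\eps/2]}|h|\ge\eps^{\kappa/c}$. Put $a=3+1/c$ and $\eta=\eps^{a\kappa}$. We have found $x'\in\Omega$ within $\eps$ of $x$ such that $|g(x')|\ge8\eta$.

Some Taylor polynomial $P$ of $g$, of degree $O(\kappa\log(1/\eps))$, satisfies $|g-P|\le\eta$ on $\Omega$. If $|g(x)|\le\eta$, then $|P(x)|\le2\eta$ and $|P(x')|\ge7\eta$. So the non-zero polynomial $P^2-9\eta^2$ has a zero in $\Omega$ within $\eps$ of $x$. Now apply Wongkew's bound to the $2\eps$-neighborhood of its zero set, and take a maximal $\eps$-separated subset of the set to be covered.
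\end{proof}

\section{How complicated can the extremal subshift be?}\label{s:complexity}
In this section we show that $K$ typically codes an interval exchange. Whenever a single tuple is under discussion, we rescale it so that $\varrho=1$. This does not change $K$, $e^u$ or $e^s$.

\begin{lemma}\label{l:calib}
Let $\bA\in\Omega$, let $\|\cdot\|$ be an extremal norm, and let $\omega\in K$. Let $v\in e^u(\omega)$ with $\|v\|=1$, and let $\ell$ be the functional with kernel $e^s(\omega)$ and $\ell(v)=1$. Then $\|A_{\omega_0}v\|=1$, and $|\ell(x)|\le\|x\|$ for all $x$.
\end{lemma}
\begin{proof}
Along a subsequence, $A_{\omega[0,n)}\to P$ and $A_{\omega[-n,0)}\to Q$, where $\|P\|=\|Q\|=\|PQ\|=1$. The image of $Q$ is $e^u(\omega)$, so $\|Pv\|=1$. Also $\|Pv\|\le\|A_{\omega_0}v\|\le1$. Finally, the kernel of $P$ is $e^s(\omega)$, so $Px=\ell(x)Pv$.
\end{proof}

Thus $e^s(\omega)$ is the direction of a supporting line to the unit ball at $v$.

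\begin{lemma}\label{l:sep}
Outside a thin set, every $\bA\in\Omega$ has the following properties.
\begin{enumerate}[label=(\alph*)]
\item If $ww'\ne w'w$, then $A_w$ and $A_{w'}$ have no common eigenvector.
\item There is $M$ such that $|A_w\pm A_{w'}|\ge e^{-Mn}$ for all $n$ and all distinct $w,w'\in\cL_n(Y)$ with the same first $2m$ letters.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Two matrices have a common complex eigenvector exactly when their commutator is singular. By Lemma~\ref{l:D}, each of these countably many polynomial conditions is non-trivial.

(b) For each $p\in\cL_{2m}(Y)$, fix a past in $Y$ that ends with $p$. If $w\in\cL(Y)$ begins with $p$, continue this past by the rest of $w$, and let $\hat w\in Y$ be a point with the resulting past. If $w$ and $w'$ both begin with $p$, then $e^u(\hat w)=A_wL$ and $e^u(\hat w')=A_{w'}L$ for one and the same line $L$.

Let $E_M$ be the set of $\bA\in\Omega$ such that $|g_{\hat w,\hat w'}(\bA)|\le e^{-Mn}$ for some $n$ and some $w,w'\in\cL_n(Y)$ with the same first $2m$ letters and different last letters. Apply Lemmas~\ref{l:nondeg} and \ref{l:cover} with $\eps=e^{-Mn/(a\kappa_0)}$. For $t>N-1$ and large $M$, the $t$-dimensional Hausdorff content of $E_M$ is at most
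\[
C\sum_{n\ge1}k^{2n}(Mn)^Ne^{-(t-N+1)Mn/(a\kappa_0)}.
\]
This tends to zero as $M\to\infty$, so $\bigcap_ME_M$ is thin.

Suppose $\bA\notin E_M$, and let $w,w'$ be as in (b). Removing their longest common suffix changes $\dist(A_wL,A_{w'}L)$ by a factor of at most $C^n$. Hence
\[
C^{-n}e^{-Mn}\le\dist(A_wL,A_{w'}L)\le C^n|A_w\pm A_{w'}|,
\]
and (b) follows with a larger $M$.
\end{proof}

\begin{lemma}\label{l:entropy}
If $\bA\in\Omega$ has both properties in Lemma~\ref{l:sep}, then $\widehat K(\bA)$ has zero topological entropy.
\end{lemma}
\begin{proof}
By Lemma~\ref{l:norms} and the variational principle, it suffices to show that an ergodic measure $\mu$ on an extremal subshift $K$ has entropy $h=0$.

Suppose first that $e^u$ or $e^s$ equals some line $L$ on a set of positive measure. The words read between successive visits to this set all give matrices that fix $L$. By property (a) they commute, so they are powers of a single word. Thus $\mu$ is periodic.

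Now suppose that the laws of $e^u$ and $e^s$ have no atoms. The boundary of the unit ball has only countably many corners and only countably many maximal segments. So by Lemma~\ref{l:calib}, each of $e^u,e^s$ is almost surely a measurable function of the other. In particular, $e^u$ is a function of the \emph{future}, and $e^s$ is a function of the \emph{past}.

Write $H$ for Shannon entropy and $I$ for mutual information, and put $H_n=H(\omega[0,n))$. Divide the real projective line into equal arcs of length comparable to $\theta^n$. Let $\xi^u_n$ and $\xi^s_n$ be the arcs containing $e^u$ and $e^s$. By Lemma~\ref{l:dom}(c), the word $\omega[-n,0)$ leaves boundedly many possibilities for $\xi^u_n$. Hence
\begin{align*}
H(\xi^u_n)&\le I\big(\omega[-n,0);\xi^u_n\big)+C\\
&\le I\big(\omega[-n,0);\omega[0,\infty)\big)+C=H_n-nh+C=o(n).
\end{align*}
In the same way, $H(\xi^s_n)=o(n)$.

Let $w=\omega[0,n)$. Take $v_0\in e^u(\omega)$ with $\|v_0\|=1$. Then $v_n=A_wv_0\in e^u(\sigma^n\omega)$ also has norm one, by Lemma~\ref{l:calib}. For $j=0,n$, take $t_j\in e^s(\sigma^j\omega)$ with $\det(v_j,t_j)=1$. Then $A_wt_0=(\det A_w)t_n$, and $|\det A_w|\le1$. So $\det A_w$ and the four lines determine $A_w$ up to sign. By Lemma~\ref{l:dom}(b), the dependence on the lines is Lipschitz, uniformly in $n$.

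Fix an integer $b$ with $\theta^b<e^{-M}$. Record the following data:
\begin{itemize}
\item the arcs $\xi^u_{bn}$ and $\xi^s_{bn}$, at both $\omega$ and $\sigma^n\omega$;
\item the number of occurrences of each letter in $w$;
\item the first $2m$ letters of $w$.
\end{itemize}
These determine $\pm A_w$ up to an error $C\theta^{bn}$. For large $n$ they therefore determine $w$, by property (b). Consequently
\[
H_n\le2H(\xi^u_{bn})+2H(\xi^s_{bn})+k\log(n+1)+2m\log k=o(n).\qedhere
\]
\end{proof}

Zero entropy leaves so few words that we can now rule out all coincidences between directions.

\begin{lemma}\label{l:inj}
Outside a thin subset of $\Omega$, the map $\omega\mapsto(e^u(\omega),e^s(\omega))$ is injective on $\widehat K(\bA)$.
\end{lemma}
\begin{proof}
If two distinct points have the same image, then after a shift there are $\omega,\omega'\in\widehat K(\bA)$ with either $\omega_{-1}\ne\omega'_{-1}$ and the same $e^u$, or $\omega_0\ne\omega'_0$ and the same $e^s$. We treat the first case; the second is symmetric. Let $E$ be the set of tuples where it occurs and $\widehat K$ has zero entropy. By Lemmas~\ref{l:sep} and \ref{l:entropy}, it suffices to show that $E$ is thin.

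Fix $\gamma>0$. For $\bA\in E$, choose $l$ with $p_{\widehat K(\bA)}(l+1)\le e^{\gamma l}$. By Lemma~\ref{l:norms}(c), $\bA$ has a neighborhood $\mathcal V$ in $\Omega$ such that the subshifts $\widehat K(\bA')$, $\bA'\in\mathcal V$, have at most $Ce^{\gamma n}$ factors of length $n$ in total. For each such factor, choose a point of $Y$ whose past ends with it.

By Lemma~\ref{l:dom}(c), the set $E\cap\mathcal V$ lies in the union of $Ce^{2\gamma n}$ sets of the form $\{|g_{\omega,\omega'}|\le C\theta^n\}$ with $\omega_{-1}\ne\omega'_{-1}$. This holds for every $n$. Lemmas~\ref{l:nondeg} and \ref{l:cover}, with $\eps=(C\theta^n)^{1/(a\kappa_0)}$, give
\[
\dim_H(E\cap\mathcal V)\le N-1+\frac{2\gamma a\kappa_0}{\log(1/\theta)}.
\]
Countably many of these neighborhoods cover $E$, so the same bound holds for $E$. The constants $a,\kappa_0,\theta$ do not depend on $\gamma$, and we let $\gamma\to0$.
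\end{proof}

A continuous injection of a subshift $X$ into $\R$ orders $X$. By an \emph{interval} we mean an order-convex subset of $X$.

\begin{definition}
A subshift $X$ has \emph{interval exchange type} if, for some such order, it has a partition into finitely many clopen intervals $I_1,\dots,I_d$ with the following property: on each $I_j$, the letter $\omega_0$ is constant and $\sigma$ is monotone, and $\sigma I_j$ is an interval.
\end{definition}

This property passes to subshifts of $X$.

\begin{theorem}\label{t:iet}
Outside a thin subset of $\Omega$, every extremal subshift has interval exchange type.
\end{theorem}
\begin{proof}
Assume the conclusion of Lemma~\ref{l:inj}. Split $K$ into finitely many small clopen pieces. On each piece, we may assume that the angles $\alpha$ of $e^u$ and $\beta$ of $e^s$ are continuous real functions with oscillation less than $\pi$, and that $\sin(\beta-\alpha)$ has constant sign. For two points of a piece, with data $(v,\ell)$ and $(v',\ell')$, Lemma~\ref{l:calib} gives the cross-ratio inequality
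\[
0\le1-\ell(v')\ell'(v)=\frac{\sin(\alpha'-\alpha)\sin(\beta'-\beta)}{\sin(\beta-\alpha)\sin(\beta'-\alpha')}.
\]
So $(\alpha'-\alpha)(\beta'-\beta)\ge0$, and $\alpha+\beta$ is injective on the piece. Adding constants to place the pieces in disjoint intervals of $\R$, we obtain an embedding of $K$.

Locally, $\sigma$ acts on both $\alpha$ and $\beta$ by the projective map of one matrix. This map is either strictly increasing or strictly decreasing. Hence $\sigma$ is locally monotone. Every clopen subset of $K$ is a finite union of clopen intervals. So we can partition $K$ into clopen intervals on which $\omega_0$ is constant and $\sigma$ is monotone. Finally, split the image of each of them into clopen intervals, and pull these back.
\end{proof}

We need two classical features of interval exchanges.

\begin{lemma}\label{l:ietprop}
Let $X$ have interval exchange type, with $d$ intervals. Then $p_X(n)\le dn$. For every invariant measure $\mu$ on $X$, the measures of all cylinders lie in one finitely generated subgroup of $\R$.
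\end{lemma}
\begin{proof}
Let $\mathcal I=\{I_1,\dots,I_d\}$ and $\mathcal I_n=\bigvee_{j=0}^{n-1}\sigma^{-j}\mathcal I$. This partition refines the partition into cylinders of length $n$, and by induction its atoms are intervals. We have $\sigma\mathcal I_{n+1}=\sigma\mathcal I\vee\mathcal I_n$, a common refinement of two partitions into intervals. So $\#\mathcal I_{n+1}\le\#\mathcal I_n+d-1$.

Let $\Lambda$ be the group generated by the numbers $\mu(I_j)$. Each atom of $\sigma\mathcal I\vee\mathcal I_n$ is a difference of two nested initial segments of $X$. Each of these segments is a union of atoms of $\sigma\mathcal I$ or a union of atoms of $\mathcal I_n$. By induction, all atoms have measure in $\Lambda$.
\end{proof}

\section{Can traces distinguish the cycles?}\label{s:schr}
This section does not involve the tuple $\bA$. We test cycles against the matrices
\[
\bS(z)=(S_0(z),\dots,S_{k-1}(z)),\qquad S_i(z)=\begin{bmatrix}z-i&-1\\1&0\end{bmatrix}.
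\]
These are the transfer matrices of the operators $(\sH_\omega\psi)_n=\psi_{n+1}+\psi_{n-1}+\omega_n\psi_n$ on $\ell^2(\Z)$. The \emph{density of states} of an invariant measure $\mu$ is the probability measure $\nu_\mu$ on $[-2,k+1]$ with moments
\[
\mom_j(\mu)=\int\langle\sH_\omega^j\delta_0,\delta_0\rangle\,d\mu(\omega).
\]
The integrand takes integer values and depends on at most $j+1$ consecutive letters. In particular, $|U|\,\mom_j(U)\in\Z$ for a periodic orbit $U$. We use the following results, all of which can be found in \cite{DF}.

\begin{itemize}
\item \emph{Thouless formula.} For ergodic $\mu$ and all $z\in\C$,
\[
\lambda(\bS(z),\mu)=\int\log|z-t|\,d\nu_\mu(t).
\]
The left side is non-negative, so $\nu_\mu$ has no atoms.
\item \emph{Kotani's theorem} \cite{Kot}. If $\mu$ is an ergodic measure on $\Sigma_k$ that is not periodic, then $\lambda(\bS(E),\mu)>0$ for Lebesgue almost every $E\in\R$.
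\item \emph{Floquet theory.} Let $U$ be generated by a word $w$ of length $q$, and put $\Delta(E)=\tr S_w(E)$. The image of $\nu_U$ under $\Delta$ is the law of $2\cos\phi$ with $\phi$ uniform. If $E$ is in the support of $\nu_U$ and $\omega\in U$, then $\sH_\omega\psi=E\psi$ has a non-zero solution with $|\psi|$ periodic. For all other real $E$, we have $q\,\nu_U(-\infty,E]\in\Z$.
\end{itemize}

\begin{definition}
A subshift is \emph{flat} if, for all sufficiently large $n$, its $n$-cycles all have the same moments $\mom_j$ for $j\le n^{1/4}$.
\end{definition}

Flatness passes to subshifts. Our aim is to show that a flat subshift of interval exchange type carries only periodic measures.

\begin{lemma}\label{l:magic}
Let $U$ be a periodic orbit of period $q$. If an invariant measure $\mu$ satisfies $\mom_j(\mu)=\mom_j(U)$ for all $j\le2q$, then $\mu$ is supported on sequences of period $q$.
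\end{lemma}
\begin{proof}
Write $\Delta(E)=E^q-cE^{q-1}+\cdots$. By hypothesis and Floquet theory,
\[
\int|\Delta(\sH_\omega)\delta_0|^2\,d\mu=\int\Delta^2\,d\nu_\mu=\int\Delta^2\,d\nu_U=2.
\]
The vector $\Delta(\sH_\omega)\delta_0$ has the entry $1$ at both sites $\pm q$. At the site $q-1$ it has the entry $\omega_0+\dots+\omega_{q-1}-c$. So this last entry vanishes almost surely. By invariance, $\omega_q=\omega_0$ almost surely.
\end{proof}

For a subshift $X$, let $\mathcal E(X)$ be the set of real $E$ such that $\sH_\omega\psi=E\psi$ has a non-zero bounded solution for some $\omega\in X$.

\begin{lemma}\label{l:zero}
Let $X$ be an infinite minimal subshift with $p_X(n)\le dn$. Suppose that all its invariant measures have the same density of states $\nu$. Then $\mathcal E(X)$ has Lebesgue measure zero.
\end{lemma}
\begin{proof}
Put $L(E)=\int\log|E-t|\,d\nu(t)$. By Kotani's theorem, $L>0$ almost everywhere.

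For $w\in\cL(X)$, let $\sH_w$ be the finite tridiagonal matrix with diagonal $w$, and put $P_w(E)=\det(E-\sH_w)$. The entries of $S_w(E)$ are, up to sign, $P_w(E)$ and the polynomials obtained by deleting the first letter of $w$, the last letter, or both.

The number $|w|^{-1}\tr\sH_w^j$ differs by $O_j(1/|w|)$ from a Birkhoff average of the integrand of $\mom_j$. All invariant measures give this integrand the same integral, so the averages converge uniformly. Hence the eigenvalue distribution of $\sH_w$ tends weakly to $\nu$ as $|w|\to\infty$. This has two consequences. First, by upper semicontinuity of the logarithm, for all $E\in\R$ and $\gamma>0$,
\begin{equation}\label{e:upper}
|S_w(E)|\le C_{E,\gamma}\,e^{(L(E)+\gamma)|w|}\qquad\text{for all }w\in\cL(X).
\end{equation}
Second, $|w|^{-1}\log|P_w|\to L$ in $L^1_{\mathrm{loc}}(\R)$, because $t\mapsto\log|\cdot-t|$ is continuous into that space.

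For infinitely many $n$ we have $p_X(n+1)-p_X(n)\le d$. The graph $G_n(X)$ is strongly connected and is not a single cycle. For these $n$, at most $2d$ edges start at vertices of out-degree at least two. Follow each such edge until the next such vertex is reached. Every later step is forced, so the path spells a word $W\in\cL(X)$, with $n\le|W|\le(d+1)n$. Every vertex lies on one of these paths. So every word of $\cL_n(X)$ is a factor of one of at most $2d$ words $W$.

As their number is bounded, we can pass to a subsequence of $n$ along which, for almost every $E$, we have $|W|^{-1}\log|P_W(E)|\to L(E)$ for all these words. Fix such an $E$ with $L=L(E)>0$. Apply \eqref{e:upper} to the two parts of $W$ on either side of a factor $w\in\cL_n(X)$. For large $n$ in the subsequence, this gives
\begin{equation}\label{e:lower}
|S_w(E)|\ge C^{-1}e^{(L-2(d+1)\gamma)n}\qquad\text{for all }w\in\cL_n(X).
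\end{equation}

Suppose that $E\in\mathcal E(X)$, with a real bounded solution $\psi$ for $\omega$. Normalize it so that $x=(\psi_0,\psi_{-1})$ is a unit vector, and let $y$ be a unit vector orthogonal to $x$. Put $T_-=S_{\omega[-\lfloor n/2\rfloor,0)}(E)$ and $T_+=S_{\omega[0,\lceil n/2\rceil)}(E)$. Then $|T_+x|$ is bounded. So is $|y^{\mathsf T}T_-|=|T_-^{-1}x|$, where we used $\det T_-=1$. Inserting $xx^{\mathsf T}+yy^{\mathsf T}$ between the two factors, we get
\[
|T_+T_-|\le C\big(|T_-|+|T_+|\big)\le Ce^{(L+\gamma)n/2}.
\]
For small $\gamma$ this contradicts \eqref{e:lower}.
\end{proof}

\begin{lemma}\label{l:minimal}
A flat minimal subshift of interval exchange type is a periodic orbit.
\end{lemma}
\begin{proof}
Suppose that $X$ is such a subshift and is infinite. By flatness and \eqref{e:circ}, all its invariant measures have the same density of states $\nu$. For large $n$, the moments of $\nu$ up to order $n^{1/4}$ are those of every $n$-cycle. Fix an invariant measure $\mu$, and let $\Lambda$ be the group given by Lemma~\ref{l:ietprop}. It is finitely generated, so $\Lambda\cap\mathbb Q=\frac1Q\Z$ for some integer $Q$. Put $F(E)=\nu(-\infty,E]$. We claim that
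\begin{equation}\label{e:label}
F(E)\in\tfrac1Q\Z\qquad\text{for all }E\notin\mathcal E(X).
\end{equation}
By Lemma~\ref{l:zero}, these $E$ are dense. Since $F$ is continuous and increases from $0$ to $1$, the claim is a contradiction.

Fix $E\notin\mathcal E(X)$. There is a neighborhood of $E$ that misses the support of $\nu_U$ for all $n$-cycles $U$ with $n$ large. Indeed, otherwise we could take solutions with periodic modulus at energies tending to $E$, and shift and normalize them so that $\max|\psi|=|\psi_0|=1$. A limit would be a non-zero bounded solution for a point of $X$. Since $\nu_U\to\nu$ weakly, $\nu$ also vanishes near $E$.

So on the supports of all these measures, the indicator function of $(-\infty,E]$ agrees with one fixed smooth function. By Jackson's theorem, this function is within $O(n^{-3})$ of a polynomial of degree at most $n^{1/4}$ on $[-2,k+1]$. Therefore
\[
\nu_U(-\infty,E]=F(E)+O(n^{-3})\qquad\text{for all $n$-cycles }U.
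\]
The left side belongs to $\frac1{|U|}\Z$, and $|U|\le dn$. Distinct fractions with denominators at most $d(n+1)$ differ by at least $(d(n+1))^{-2}$. So for large $n$, all $n$-cycles and $(n+1)$-cycles give the same fraction. This fraction must then be $F(E)$. Let $b$ be its reduced denominator.

For large $n$, the number $b$ divides the length of every simple cycle of $G_n(X)$, and hence of every closed path. The graph is strongly connected, so its vertices can be labelled by $\Z/b\Z$ in such a way that each edge adds one to the label. The union of the cylinders with label zero has measure $1/b$. Thus $1/b\in\Lambda$, which proves \eqref{e:label}.
\end{proof}

\begin{theorem}\label{t:rigid}
Let $X$ be a flat subshift of interval exchange type. Then there are $q$ and $n$ such that every invariant measure on $X^{(n)}$ is supported on sequences of period $q$.
\end{theorem}
\begin{proof}
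By Lemma~\ref{l:minimal}, $X$ contains a periodic orbit $U$. Put $q=|U|$. This orbit is an $n$-cycle for all $n\ge q$. For large $n$, flatness and \eqref{e:circ} show that every invariant measure on $X^{(n)}$ has the same moments as $U$ up to order $2q$. Now apply Lemma~\ref{l:magic}.
\end{proof}

\section{Generic stability}\label{s:stable}
We return to the ball $\Omega$. For a periodic orbit $U\subseteq Y$, write $\lambda_U(\bA)=\lambda(\bA,U)$. The first lemma carries information from the Schr\"odinger matrices back to $\Omega$.

\begin{lemma}\label{l:transfer}
There are $C,\vartheta>0$ such that the following hold for all periodic orbits $U,V\subseteq Y$.
\begin{enumerate}[label=(\alph*)]
\item At real points, $\lambda_U-\lambda_V$ agrees with a holomorphic function on $\Omega_{10}$ that is bounded by $C$.
\item For all $j\ge0$, we have $|\mom_j(U)-\mom_j(V)|\le C^{j+1}\big(\max_\Omega|\lambda_U-\lambda_V|\big)^{\vartheta}$.
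\end{enumerate}
\end{lemma}
\begin{proof}
By Lemma~\ref{l:D}, the open set $\mathcal W=\Omega_{20}\cup\cD$ is connected. By Lemma~\ref{l:dom}(d), the function $h=\lambda_U-\lambda_V$ is pluriharmonic on it. We have
\[
\tfrac12\min_i\log|\det A_i|\le\lambda_U\le\max_i\log|A_i|.
\]
So $h$ and its derivatives are bounded on compact subsets of $\mathcal W$, uniformly in $U$ and $V$.

On $\Omega_{20}$ the dominant eigenvalues are holomorphic and non-zero. At real points they are real and have constant sign. Taking logarithms, we get $h=\operatorname{Re}G$, where $G$ is holomorphic and real at real points. The Borel--Carath\'eodory inequality gives (a).

Put $\gamma=\max_\Omega|h|$. By Lemma~\ref{l:twoconst} and Cauchy's estimate, $|dG|\le C\gamma^{\vartheta'}$ on $\overline{\Omega_1}$ for some $\vartheta'>0$. Now $dG=2\,\partial h$, and the coefficients of $\partial h$ are holomorphic on all of $\mathcal W$. The compact set $T=\{\bS(z):|z|=k+2\}$ lies in $\cD$, since each map $\zeta\mapsto z-i-1/\zeta$ sends $\{|\zeta|\ge1\}$ into $\{|\zeta|\ge2\}$. Apply Lemma~\ref{l:twoconst} again, on a relatively compact connected open subset of $\mathcal W$ that contains $\overline{\Omega_1}\cup T$. We obtain $|\partial h|\le C\gamma^\vartheta$ on $T$. By the Thouless formula,
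\[
2\,\frac{\partial}{\partial z}h(\bS(z))=\sum_{j\ge0}\big(\mom_j(U)-\mom_j(V)\big)z^{-j-1}\qquad(|z|>k+1).
\]
Cauchy's formula on the circle $|z|=k+2$ gives (b).
\end{proof}

\begin{lemma}\label{l:near}
Let $K$ be an extremal subshift of $\bA\in\Omega$. For $n\ge2m$, every $n$-cycle $U$ of $K$ lies in $Y$ and satisfies $|\lambda_U(\bA)-\log\varrho|\le C\theta^n$.
\end{lemma}
\begin{proof}
The first assertion follows from $K\subseteq Y$. On $Y$, put $\varphi(\omega)=\log(\|A_{\omega_0}v\|/\|v\|)$, where $v$ spans $e^u(\omega)$. The average of $\varphi$ over $U$ is $\lambda_U(\bA)$. By Lemma~\ref{l:calib}, $\varphi=\log\varrho$ on $K$. Every point of $U$ agrees with a point of $K$ on $[-n,0]$, and Lemma~\ref{l:dom}(c) finishes the proof.
\end{proof}

\begin{lemma}\label{l:flat}
Outside a thin subset of $\Omega$, every extremal subshift is flat.
\end{lemma}
\begin{proof}
Fix $d$. Let $E$ be the set of tuples in $\Omega$ that have a non-flat extremal subshift $K$ with $p_K(n)\le dn$ for all $n$. By Theorem~\ref{t:iet} and Lemma~\ref{l:ietprop}, it suffices to show that $E$ is thin. Constants may now depend on $d$.

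Put $l=\lceil n^{1/3}\rceil$. Let $\mathcal C_n$ be the set of periodic orbits in $Y$ that have period at most $dn$ and at most $dl$ factors of length $l$. Such an orbit is specified by its period, a list of $dl$ words of length $l$, and at most $dn/l+1$ choices from this list. So
\[
\#\mathcal C_n\le dn\cdot k^{dl^2}(dl)^{dn/l+1}\le\exp\big(Cn^{2/3}\log n\big).
\]
Call a pair $U,V\in\mathcal C_n$ \emph{distinguished} if $\mom_j(U)\ne\mom_j(V)$ for some $j\le n^{1/4}$. These two moments then differ by at least $(dn)^{-2}$. By Lemma~\ref{l:transfer}(b),
\begin{equation}\label{e:big}
\max_\Omega|\lambda_U-\lambda_V|\ge\exp\big(-Cn^{1/4}\big).
\end{equation}

Let $\bA\in E$. For infinitely many $n$, two $n$-cycles $U,V$ of $K$ form a distinguished pair. By Lemma~\ref{l:near}, they satisfy $|\lambda_U(\bA)-\lambda_V(\bA)|\le C\theta^n$.

For a fixed distinguished pair, apply Lemma~\ref{l:cover} to the function of Lemma~\ref{l:transfer}(a), divided by its bound. By \eqref{e:big} we may take $\kappa=Cn^{1/4}$. The set where $|\lambda_U-\lambda_V|\le C\theta^n$ is then covered, for large $n$, by $Cn^N\eps_n^{1-N}$ balls of radius $\eps_n=\exp(-cn^{3/4})$. Here $c>0$ is a constant. For every $t>N-1$,
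\[
\sum_n(\#\mathcal C_n)^2\,n^N\eps_n^{\,t-N+1}<\infty,
\]
because $2/3<3/4$. Every tail of this series corresponds to a cover of $E$. So $E$ has $t$-dimensional Hausdorff measure zero.
\end{proof}

We can now put the pieces together.

\begin{theorem}\label{t:local}
Outside a thin set, every tuple in the interior of $\Omega$ is stable.
\end{theorem}
\begin{proof}
Discard the thin sets of Theorem~\ref{t:iet} and Lemma~\ref{l:flat}. Also discard the zeros of those functions $\lambda_U-\lambda_V$, for periodic orbits $U,V\subseteq Y$, that do not vanish identically on $\Omega$. Let $\bA$ be a remaining interior point. By Theorem~\ref{t:rigid} and Lemma~\ref{l:norms}(b), its ergodic maximizing measures form a finite set $\mathcal M$ of periodic orbits.

Let $U,V\in\mathcal M$, generated by primitive words $w,w'$. Then $\lambda_U=\lambda_V$ on all of $\Omega$. By Lemma~\ref{l:transfer}(b) all their moments agree, so Lemma~\ref{l:magic} gives $|w|=|w'|$. Thus $\rho(A_w)=\rho(A_{w'})$ on $\Omega$. Rescaling one matrix at a time shows that $w$ and $w'$ contain each letter equally often, so $\det A_w=\det A_{w'}$. The eigenvalues are real, and hence $(\tr A_w)^2=(\tr A_{w'})^2$ on $\Omega$. So the two trace polynomials agree up to a sign, and the tuple of identity matrices shows that the sign is $+$. Therefore $w$ and $w'$ are isospectral.

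Suppose that tuples $\bA_j\to\bA$ have ergodic maximizing measures $\mu^j\notin\mathcal M$. By Lemma~\ref{l:norms}(a), after passing to a subsequence, extremal norms for $\bA_j$ converge to an extremal norm for $\bA$. Let $K$ be its extremal subshift, and take $q,n$ from Theorem~\ref{t:rigid}. By Lemma~\ref{l:norms}(b) and (c), $\mu^j$ is supported on $K^{(n)}$ for large $j$. So it is one of the finitely many orbits of period $q$. Along a further subsequence $\mu^j$ is constant, and by continuity it is maximizing for $\bA$. This is a contradiction.

So near $\bA$, every ergodic maximizing measure belongs to $\mathcal M$. At least one exists, and all members of $\mathcal M$ have the same exponent. Hence all of them are maximizing.
\end{proof}

\begin{proof}[Proof of the upper bounds in Theorems~\ref{t:pairs} and \ref{t:tuples}]
Reducible tuples form a thin set, and Lemma~\ref{l:conformal} handles the tuples with $\varrho^2=\max_i|\det A_i|$. The rest of $\cR_k$ is covered by the interiors of countably many rescaled balls $\Omega$, to which Theorem~\ref{t:local} applies. So the non-stable tuples in $\cR_k$ form a thin set. A pair of invertible matrices outside $\cR_2$ has a negative determinant. It is covered by Lemma~\ref{l:negative}, after swapping the matrices if necessary.
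\end{proof}

\section{How large is the set of counterexamples?}\label{s:sharp}
A tuple with no SMP is not stable, so it remains to find enough such tuples. We use the argument of Bousch and Mairesse \cite{BM}, as it is applied in \cite{Gao}.

Let $\mu^{(\gamma)}$, $\gamma\in[0,1]$, be the Sturmian measure that gives frequency $\gamma$ to the letter $1$. It depends continuously on $\gamma$, and it is periodic exactly when $\gamma$ is rational. The co-parallel pairs form a non-empty open set of irreducible pairs with positive determinants. This set is invariant under rescaling either matrix. By \cite[Theorem 9.8]{Las}, a co-parallel pair has exactly one Sturmian maximizing measure, and any SMP is Sturmian.

\begin{proof}[Proof of the lower bounds in Theorems~\ref{t:pairs} and \ref{t:tuples}]
Let $(A,B)$ range over a closed ball of co-parallel pairs. The function $f(\gamma)=\lambda((A,B),\mu^{(\gamma)})$ is upper semicontinuous and uniformly bounded. The Sturmian maximizing measure of $(A,tB)$ corresponds to the unique maximizer $\gamma(t)$ of $f(\gamma)+\gamma\log t$. So $\gamma(t)$ is continuous. It tends to $0$ as $t\to0$ and to $1$ as $t\to\infty$, uniformly in $(A,B)$. Hence $\gamma(t)=1/\sqrt2$ for some $t$ in a fixed compact subset of $(0,\infty)$. For this $t$, the pair $(A,tB)$ has no SMP.

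These pairs lie in a compact set of irreducible pairs. By Lemma~\ref{l:norms}(a), there is $\eps>0$ such that matrices of Euclidean norm less than $\eps$ have extremal norm less than $\JSR(A,tB)$. Adjoin any $k-2$ such matrices with positive determinants. This changes neither the joint spectral radius nor the absence of an SMP.

It follows that the locally Lipschitz map
\[
(A_0,A_1,A_2,\dots)\mapsto(A_0,A_1/|A_1|,A_2,\dots)
\]
sends the tuples in $\cR_k$ with no SMP onto a set containing an open piece of a hypersurface. So these tuples form a set of dimension at least $4k-1$.
\end{proof}

This completes the proofs of both theorems.

\begin{corollary}\label{c:slices}
For Lebesgue almost every pair $(A,B)$, the set of $t>0$ for which $(A,tB)$ is not stable is closed in $(0,\infty)$ and has Hausdorff dimension zero.
\end{corollary}
\begin{proof}
For each $\eps>0$, the non-stable pairs have $(7+\eps)$-dimensional Hausdorff measure zero. Apply Eilenberg's inequality \cite[Theorem 7.7]{Mat} in local charts to the map $(A,B)\mapsto(A,B/|B|)$. Almost every fiber meets this set in a set of $\eps$-dimensional measure zero. Let $\eps\to0$ along a sequence.
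\end{proof}

\section{The remaining cases}\label{s:open}
Our results do not cover the following.
\begin{enumerate}
\item \emph{Three or more real $2\times2$ matrices, in general.} The hypothesis $\bA^0\in\cR_k$ was used only to know that $\Omega_{20}$ meets $\cD$, in Lemmas~\ref{l:nondeg} and \ref{l:transfer}. We do not know how to carry out these two analytic continuations when a determinant is negative and there is no common invariant disc.
\item \emph{Complex matrices and higher dimensions.} Section~\ref{s:complexity} relies on the order of the real projective line, which has no substitute there.
\item \emph{Which words occur.} In the anti-parallel and complex-eigenvalue regions, we prove that an SMP typically exists and is locally constant. We do not give a list of the possible words, or a bound on their length.
\end{enumerate}

\end{document}
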